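# Coarsening Kinetics of Dilute Vortices in the Two-Dimensional Model E: Absence of a Logarithmic Correction

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study vortex annihilation in the two-dimensional model E at zero temperature, starting from the full nonlinear field equations. Nam, Kim and Lee fitted simulations of this model with a logarithmically divergent vortex mobility and deduced the growth law $L(t)\sim(t\ln t)^{1/2}$. We prove that the mobility tends to a finite constant $1/\gamma$, given by a variational formula. A vortex-antivortex pair of size $R$ lives for a time $(1+o(1))\,\gamma R^2/8\pi\Gamma$, where $\Gamma$ is the kinetic coefficient, so the argument of those authors gives $L\sim t^{1/2}$ with no logarithm. More generally, almost every neutral arrangement of finitely many vortices, dilated by $R\to\infty$, follows an overdamped Coulomb gas on the time scale $R^2$. The convergence holds through every annihilation, until the system is ordered.

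## I. INTRODUCTION

After a quench into an ordered phase, a planar $O(2)$ system orders by eliminating vortex-antivortex pairs [1]. The growth law therefore depends on the friction felt by a vortex. For purely relaxational dynamics (model A) the friction grows as the logarithm of the vortex spacing, which leads to $L(t)\sim(t/\ln t)^{1/2}$ [2].

In planar magnets and superfluids the order parameter also precesses in a conserved field. The simplest description of this effect is model E [3,4]. Nam, Kim and Lee [5] simulated its zero-temperature coarsening and measured an effective growth exponent $0.54(1)$. They identified $L(t)$ with the size of a pair whose lifetime is $t$, postulated a mobility $\mu_0+\mu_1\ln(R/r_0)$, and fitted $\mu_1>0$. This gives a lifetime of order $R^2/\ln R$, and hence $L\sim(t\ln t)^{1/2}$. The derivation of the mobility from the field equations was left open. The same interpretation was later applied to the Hamiltonian XY model [6].

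Earlier work on mutual friction points to a different answer. Onuki [7] calculated the linear response of one steadily moving vortex near the $\lambda$ point, and found that the reversible coupling confines dissipation to the vicinity of the core (see also Ref. [8]). The same mechanism makes the flux-flow drag in superconductors finite [9]. A finite friction was also found in resistively shunted Josephson arrays [10]. The idea of a finite drag is thus not ours. These arguments, however, do not control the nonlinear evolution of several vortices, their annihilation, or the sound they emit.

Rigorous motion laws are known for model A [11], including collisions [12,13], and for superconductors driven by a current [14]. In all of these the friction is logarithmically large, and the core structure drops out at leading order. In model E the core determines the leading order, and the energy released by an annihilation can be stored in sound. We know of no earlier rigorous motion law for this model.

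In this work we prove such a law, with the exact friction coefficient, up to complete ordering. It shows that $\mu_1=0$. From Refs. [12,13] we borrow the strategy of analyzing the field at times of small dissipation. The additional ingredients are a dispersive bound on the emitted sound and a force balance in which the conserved field cancels the logarithm. Our results concern finitely many well-separated vortices in the plane. They do not cover the infinite-temperature quench of an infinite system.

## II. THE MODEL E

Let $\psi=\phi_1+i\phi_2$ be the order parameter and $m$ the conserved field. With $(a,b)=\mathrm{Re}\,\bar ab$, define

$$h=1-|\psi|^2,\qquad w=\nabla^2\psi+h\psi,\qquad j=(i\psi,\nabla\psi).$$

Note that $\nabla\cdot j=(i\psi,w)$. The zero-temperature equations of Ref. [5] are

$$\partial_t\psi=igKm\psi+\Gamma w,\qquad \partial_tm=g\nabla\cdot j+DK\nabla^2m .$$

Measuring time in units of $1/\Gamma$ and setting $\Phi=gKm/\Gamma$, we obtain

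$$\partial_t\psi=i\Phi\psi+w,\qquad \alpha\,\partial_t\Phi=\nabla\cdot j+\sigma\nabla^2\Phi, \tag{1}$$

with $\alpha=\Gamma^2/g^2K$ and $\sigma=\Gamma D/g^2$. We allow any $\alpha,\sigma>0$. The simulations of Ref. [5] have $\alpha=\sigma=1$.

We take initial data on $\mathbb R^2$ with $|\psi|\le1$ and with $\psi-1$ and $\Phi$ in all Sobolev spaces $H^k$. The maximum principle preserves $|\psi|\le1$. Together with the energy bound below, the usual parabolic bootstrap then gives a global smooth solution. We write $\|\cdot\|$ for the $L^2$ norm and $\mathcal E=\frac12|\nabla\psi|^2+\frac14h^2$. Direct differentiation gives three identities:

$$H=\int\mathcal E+\frac\alpha2\|\Phi\|^2,\qquad -\dot H=\mathcal D\equiv\|w\|^2+\sigma\|\nabla\Phi\|^2, \tag{2}$$

$$\partial_tj=\nabla\Phi+\nabla(\nabla\cdot j)+V,\qquad V=2(iw,\nabla\psi)-h\nabla\Phi, \tag{3}$$

$$\partial_lS_{kl}=(\partial_k\psi,w),\qquad S_{kl}=(\partial_k\psi,\partial_l\psi)-\delta_{kl}\mathcal E. \tag{4}$$

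The static vortex of charge $q=\pm1$ is $U=U_q=f(r)e^{iq\theta}$. Its profile satisfies $0<f<1$ for $r>0$, $f(0)=0$ and $f'(0)>0$, while $1-f=O(r^{-2})$ and $f'=O(r^{-3})$ at infinity [15]. We use two classification results for smooth solutions of $\nabla^2v+(1-|v|^2)v=0$ on $\mathbb R^2$ with $\int(1-|v|^2)^2<\infty$.

* Such a solution has $|v|\to1$ at infinity, and $\int(1-|v|^2)^2=2\pi q^2$, where $q$ is its degree. If $q=0$, it is constant [16].
* If $q=\pm1$, it equals $U_q$ up to a translation and a constant phase [17].

For a unit vector $e$, define the friction coefficient by

$$\gamma=\min_\zeta\int\Big(|\partial_eU+i\zeta U|^2+\sigma|\nabla\zeta|^2\Big), \tag{5}$$

where $\zeta$ is real. Write $\zeta$ as an $H^1$ function plus a fixed smooth function equal to $-q\partial_e\theta$ for $r>1$. The functional is then finite, strictly convex and coercive, so it has a unique minimizer $\zeta_e$. With $\xi_e=\partial_eU+i\zeta_eU$, the Euler-Lagrange equation is

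$$\sigma\nabla^2\zeta_e=(iU,\xi_e)=f^2(\zeta_e+q\partial_e\theta). \tag{6}$$

Since $\partial_e\theta$ is harmonic, $\zeta_e+q\partial_e\theta$ solves a screened equation and decays exponentially. Thus $\zeta_e$ is odd, with $\zeta_e=O(r^{-1})$ and $\nabla\zeta_e=O(r^{-2})$. The function $\xi_e$ is even and $O(r^{-3})$. By (6) and rotational symmetry,

$$\int(\xi_e,\partial_{e'}U)=\int\big[(\xi_e,\xi_{e'})+\sigma\nabla\zeta_e\cdot\nabla\zeta_{e'}\big]=\gamma\,e\cdot e'. \tag{7}$$

For $e=(1,0)$, symmetry gives $\zeta=q\,y(r)\sin\theta$, so that

$$\gamma=\pi\min_y\int_0^\infty\Big[f'^2+f^2(y-1/r)^2+\sigma(y'^2+y^2/r^2)\Big]r\,dr .$$

Dropping $y'^2$ and minimizing pointwise gives a lower bound. The trial function $y=\min(r/\sigma,1/r)$ gives an upper bound. The result is

$$\int_0^\infty\frac{\sigma f^2\,dr}{r(\sigma+r^2f^2)}\ \le\ \frac\gamma\pi-\int_0^\infty f'^2r\,dr\ \le\ 2+\int_0^{\sqrt\sigma}\frac{f^2}{r}\,dr. \tag{8}$$

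Hence $0<\gamma<\infty$. In the model A limit $g\to0$, Eq. (8) gives $\gamma=\pi\ln\sqrt\sigma+O(1)$. The screening length $\sqrt\sigma$ takes the place of the vortex spacing in the model A logarithm.

## III. ANALYTICAL RESULTS AND DISCUSSIONS

### A. The motion law and the growth law

Consider $N$ distinct points $a_i$ with charges $q_i=\pm1$ of sum zero, moving according to

$$\gamma\frac{da_i}{ds}=-\nabla_iW,\qquad W=-2\pi\sum_{i<k}q_iq_k\ln|a_i-a_k|. \tag{9}$$

Opposite charges are removed when they meet, and $n(s)$ denotes the number remaining. We call the initial arrangement *regular* if each singularity of (9) is a collision of one opposite pair, with all other distances staying positive. Almost every arrangement is regular (Sec. III F). Between collisions, neutrality gives

$$\frac d{ds}\sum_i|a_i|^2=-\frac{2\pi n}\gamma . \tag{10}$$

A regular arrangement therefore disappears at a finite time $s_*$.

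Subscripts $L$ and $T$ denote the longitudinal and transverse parts of a vector field. Let $\Pi$ project onto wave numbers $|k|\le k_0=R^{-1/2}$. We consider initial data for (1), indexed by $R\to\infty$, with the following properties.

* **(A1)** $H(0)\le(N+1)\pi\ln R$.
* **(A2)** $\int\eta(x/R)\,\mathrm{curl}\,j\,dx\to2\pi\sum_i q_i\eta(a_i(0))$ for every $\eta\in C_c^\infty$.
* **(A3)** $\|\Pi j_L\|+\|\Pi\Phi\|\to0$.

The vortices themselves cost $N\pi\ln R+O(1)$, so these conditions allow short-wavelength disturbances whose energy diverges with $R$.

For an example, take $\Phi=0$ and $\psi=\prod_iF(|x-Ra_i|)e^{iq_i\theta_i}$. Here $\theta_i$ is the polar angle about $Ra_i$, and $F$ is a smooth increasing profile with $F(r)=r$ near $0$ and $F=1$ for $r\ge1$. Cut off the total phase, which is $O(R/|x|)$ at large distance, at $|x|\sim R^2$. Then $j$ differs from the divergence-free field $\sum q_i\nabla\theta_i$ by a term bounded in $L^1$ and a term of $L^2$ norm $O(1/R)$. This gives (A2) and (A3), and $H=N\pi\ln R+O(1)$ gives (A1).

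**Theorem.** *Let the arrangement be regular and assume (A1)–(A3). As $R\to\infty$, for every $s>0$ that is not a collision time and every $\eta\in C_c^\infty$,*

$$\int\eta(x/R)\,\mathrm{curl}\,j(x,R^2s)\,dx\to2\pi\sum_iq_i\eta(a_i(s)),\qquad H(R^2s)=\pi n(s)\ln R+O(1).$$

*The last time at which $\psi$ has a zero is $(s_*+o(1))R^2$.*

A single pair is always regular, and (9) gives $d|a_1-a_2|^2/ds=-8\pi/\gamma$. In the original time units, the lifetime of a pair of size $R$ and the length defined from it in Ref. [5] are therefore

$$\tau(R)=\frac{\gamma R^2}{8\pi\Gamma}\,(1+o(1)),\qquad L(t)=\Big(\frac{8\pi\Gamma t}{\gamma}\Big)^{1/2}(1+o(1)). \tag{11}$$

The amplitude depends on $D$ and $g$ only through $\Gamma D/g^2$, and it is independent of $K$.

The proof occupies Secs. III B–E. We put $\Lambda=\ln R$, and $C$ denotes constants independent of $R$. Estimates are proved along an arbitrary sequence $R\to\infty$ with arbitrary admissible times, after passing to a subsequence. They are therefore uniform in those times.

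By (A1) and (2),

$$H\le C\Lambda,\qquad\int_0^\infty\mathcal D\,dt\le C\Lambda,\qquad\|V\|_{L^1}\le C(\Lambda\mathcal D)^{1/2}.$$

For $\frac12<p<1$, call a time *$p$-calm* if $\mathcal D\le R^{-2p}$. The other times have total length less than $T_p=CR^{2p}\Lambda$. Taking the curl of (3) shows that, for every compactly supported 1-Lipschitz function $\eta$,

$$\Big|\int\eta\,\big[\mathrm{curl}\,j(t')-\mathrm{curl}\,j(t)\big]\Big|\le C\Lambda^{1/2}\int_t^{t'}\mathcal D^{1/2}\le C\Lambda\,|t'-t|^{1/2}. \tag{12}$$

### B. Emission of sound

An annihilation releases an energy of order $\Lambda$. We first show that this energy is not stored in sound.

**Lemma 1.** *At $p$-calm times, $\|j_L\|+\|\Phi\|=o(1)$.*

*Proof.* Wave numbers above $k_0$ contribute at most $C\mathcal D^{1/2}/k_0=o(1)$.

By (1) and (3), the pair $(\Pi j_L,\Pi\Phi)$ obeys a linear damped wave system forced by $\Pi V_L$. Its free evolution does not increase $\|j_L\|^2+\alpha\|\Phi\|^2$, and so is $o(1)$ by (A3). The forced part $(J,\Phi_1)$ satisfies

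$$\tfrac12\big(\|J\|^2+\alpha\|\Phi_1\|^2\big)(t)\le\int_0^t\!\!\int J\cdot V .$$

Here $J$ is the retarded space-time convolution of $V$ with

$$\mathcal K(x,t)=\int_{|k|\le k_0}\frac{d^2k}{(2\pi)^2}\,e^{ik\cdot x}\,\hat k\otimes\hat k\;e^{-\nu k^2t}\Big[\cos\omega t-\frac{\nu'k^2}{\omega}\sin\omega t\Big],$$

where $\nu=(1+\sigma/\alpha)/2$, $\nu'=(1-\sigma/\alpha)/2$, $\omega^2=c^2k^2-\nu'^2k^4$ and $c=\alpha^{-1/2}$.

Put $\kappa=\min(k_0,t^{-1/2})$. Trivially $|\mathcal K|\le C\kappa^2$. There are two cases.

* If $|x|\ge ct/2$, the angular integral is a combination of Bessel functions of size $O((k|x|)^{-1/2})$. This gives $|\mathcal K|\le Ct^{-1/2}\kappa^{3/2}$.
* If $|x|\le ct/2$, the phases $k\cdot x\pm\omega t$ have radial derivative at least $ct/4$ in modulus. One integration by parts in $|k|$ gives $|\mathcal K|\le C\kappa/t$. The geometric mean with $C\kappa^2$ is again $Ct^{-1/2}\kappa^{3/2}$.

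Thus $\int_0^\infty\sup_x|\mathcal K|\,dt\le Ck_0^{1/2}$. By Young's inequality, the energy of the forced part is at most

$$Ck_0^{1/2}\int_0^\infty\|V\|_{L^1}^2\,dt\le CR^{-1/4}\Lambda^2\to0.\qquad\square$$

### C. Structure of the field at calm times

We write $o_\rho$ for a quantity that vanishes when first $R\to\infty$ and then $\rho\to\infty$.

**Lemma 2.** *Take any sequence of $p$-calm times. Along a subsequence there are finitely many cores $x_k$, with diverging mutual distances and nonzero degrees $q_k$ of sum zero, with the following properties.*

(a) *$\pi p\sum q_k^2\le\lim H/\Lambda$.*

(b) *$\psi(x_k+\cdot)$ converges in $H^2_{\rm loc}$ to a static solution of degree $q_k$. If $|q_k|=1$, the limit can be taken to be $e^{i\vartheta_k}U_{q_k}$. About points whose distance from the cores diverges, every limit is a constant of modulus one.*

(c) *Let $\Omega_\rho=\mathbb R^2\setminus\bigcup_k B_\rho(x_k)$ and $u_*=\sum q_k\nabla\theta(x-x_k)$. Then*

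$$\int_{\Omega_\rho}\big(|\nabla\psi-i\psi u_*|^2+h^2\big)=o_\rho .$$

(d) *$H=W(\{x_k\})+O(1)$.*

(e) *$\int\eta\,\mathrm{curl}\,j=2\pi\sum q_k\eta(x_k)+O(\Lambda)$ for compactly supported 1-Lipschitz $\eta$.*

*Proof of (a) and (b).* Since $|\psi|\le1$ and $\|w\|\to0$, elliptic estimates show that translates of $\psi$ are compact in $H^2_{\rm loc}$. Their limits are static solutions. Contracting (4) with the position vector on any disc of radius $\varrho\le R^p/\Lambda$ gives the Pohozaev inequality

$$\varrho\oint_{\partial B_\varrho}\mathcal E\ \ge\ \tfrac12\int_{B_\varrho}h^2-\varrho\|\nabla\psi\|\|w\|\ \ge\ \tfrac12\int_{B_\varrho}h^2-o(1). \tag{13}$$

Take any finite set of points $x_k$ with diverging mutual distances, and fix $\rho$. Call $\varrho\in[2\rho,R^p/\Lambda]$ admissible if no mutual distance lies in $(\varrho/4,4\varrho)$. The excluded radii have bounded measure $\int d\varrho/\varrho$.

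For admissible $\varrho$, the points form clusters of diameter at most $\varrho/4$, separated by at least $4\varrho$. Draw the circle of radius $\varrho$ about the lowest-numbered point of each cluster. All these circles, for all admissible $\varrho$, are disjoint. Integrating (13) against $d\varrho/\varrho$ gives

$$H\ge(p-o(1))\,\Lambda\,\Big[\sum_k\tfrac12\int_{B_\rho(x_k)}h^2-o(1)\Big].$$

Since $\rho$ is arbitrary, every local limit has $\int h^2<\infty$. The results of Refs. [16,17] then apply, and (a) holds for any such set of points.

Now choose successively points at which $|\psi|\le\frac12$, each at diverging distance from the previous ones. Each has nonzero degree, so by (a) the process terminates. The set $\{|\psi|\le\frac12\}$ is then contained in discs $B_{\rho_0}(x_k)$ with $\rho_0$ fixed. A limit about far-away points has no zero, so it has degree zero and is constant. This proves (b), and shows that $\sup_{\Omega_\rho}h=o_\rho$. The degrees sum to zero because $\psi\to1$ at infinity.

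*Proof of (c).* Define $u=j/\max(|\psi|^2,\frac14)$, which is the phase gradient outside the cores. It satisfies

$$\mathrm{curl}\,u=4\cdot\mathbf 1_{|\psi|<1/2}\,\mathrm{curl}\,j .$$

This vorticity is supported in the discs $B_{\rho_0}(x_k)$, has integral $2\pi q_k$ over each, and is bounded in $L^2$. The Biot-Savart law gives

$$|u_T-u_*|\le C\sum_k|x-x_k|^{-2}\quad\text{on }\Omega_{2\rho_0}.$$

In particular, the $L^4$ and $L^\infty$ norms of $u_T$ on $\Omega_\rho$ are $o_\rho$.

Let $X=\|u_L\|$. Outside the cores we have $|\nabla\psi|^2\le|\nabla h|^2+|u|^2$ and $u-j=hu$. Multiply the identity

$$-\nabla^2h+2|\psi|^2h=2|\nabla\psi|^2+2(\psi,w)$$

by $\eta^2h$, where $\eta=1$ on $\Omega_\rho$, $\eta=0$ off $\Omega_{\rho/2}$, and $|\nabla\eta|\le C/\rho$. The terms that arise are controlled by

$$\int|\nabla\eta|^2h^2=o_\rho,\qquad \int\eta^2h|u|^2\le o_\rho\big(\|\eta h\|+X^2\big),\qquad\int\eta^2h|\nabla h|^2\le o_\rho\|\eta\nabla h\|^2,$$

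and by $\|w\|\to0$. Absorbing the small terms, we find

$$\int_{\Omega_\rho}\big(|\nabla h|^2+h^2+h|u|^2\big)\le o_\rho(1+X^2). \tag{14}$$

This also bounds $\int_{\Omega_\rho}|u-j|^2$, because $h^2\le h$.

Since $u_L=j_L+(u-j)_L$, Lemma 1 gives $X\le C_\rho+o_\rho(1+X)$. Fixing $\rho$ large shows that $X$ is bounded, so the right side of (14) is $o_\rho$.

Next split $u-j$ into its parts outside and inside the discs $B_{\rho'}(x_k)$. The first part has norm $o_{\rho'}$. The longitudinal projection of the second is bounded by $C_{\rho'}\sum|x-x_k|^{-2}$ on $\Omega_{2\rho'}$. Taking $\rho\gg\rho'$, we conclude that $\int_{\Omega_\rho}|u_L|^2=o_\rho$. Finally, $|\nabla\psi-i\psi u|\le|\nabla h|$ outside the cores, and (c) follows.

*Proof of (d) and (e).* By (b), (14), Lemma 1 and the bound on $X$,

$$H=\tfrac12\|u_T\|^2+O(1)=-\frac1{4\pi}\iint\mathrm{curl}\,u(x)\,\mathrm{curl}\,u(x')\ln|x-x'|+O(1).$$

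The self-interactions of the cores are bounded, and the cross terms give $W+o(1)$. This proves (d). Part (e) follows from the form of $\mathrm{curl}\,u$ and from

$$\|u-j\|_{L^1}\le4\|h\|\|\nabla\psi\|\le C\Lambda.\qquad\square$$

From now on fix $\frac{N+1}{N+2}<\beta<\beta'<1$, and let "calm" mean $\beta$-calm. The number $\sum q_k^2$ is even because $\sum q_k=0$. For even $n\le N$, part (a) therefore gives a counting rule at calm times:

$$H\le(n+1)\pi\Lambda\quad\Longrightarrow\quad\sum q_k^2\le n. \tag{15}$$

To define vortex positions precisely, fix a radial mollifier $\chi_0$ so narrow that $\chi_0*U$ has only one zero, which is nondegenerate and lies at the origin. When all cores have unit degree, part (b) shows that $\chi_0*\psi$ has exactly one zero $b_k=x_k+o(1)$ at each core, and no others. We use $b_k$ as the position of the vortex.

### D. Force balance on a vortex

**Lemma 3.** *Let $\theta_0=\gamma/64\pi N$ and $R^{\beta'}\le r\le CR$. Suppose that at a calm time $t_0$ we have $H\le(n+1)\pi\Lambda$, and that there are $n$ unit vortices with mutual distances at least $r$. Then the same vortices, and no others, are present at every calm time $t\in[t_0,t_0+\theta_0r^2]$. They stay within $r/4$ of their starting points, and*

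$$\gamma\,[b_i(t)-b_i(t_0)]=-\int_{t_0}^t\nabla_iW(b)\,dt'+o(r). \tag{16}$$

*Here $b_i$ is interpolated across non-calm times, and the error is uniform in $t_0$, $t$ and $r$.*

*Proof.* We work as long as all displacements are at most $r/4$, and check at the end that this restriction is never reached.

*Step 1: following the vortices.* Let $t<t'$ be calm times with $t'-t\le2T_\beta$. Apply (12) and Lemma 2(e) to the cones $\eta=(r/8-|x-b_i(t)|)_+$. Since $\Lambda T_\beta^{1/2}=o(r)$, each of the $n$ disjoint supports contains a core at time $t'$. By (15), each contains exactly one unit vortex, and there are no other cores. The same comparison shows that the signs are unchanged and that

$$|b_i(t')-b_i(t)|\le C\Lambda\Big(1+\int_t^{t'}\mathcal D^{1/2}\Big)=o(r).$$

A better bound holds over short intervals. Let $\bar\Phi$ be the mean of $\Phi$ on the fixed disc $B_2(b_i(t))$. By (1) and the Poincaré inequality, the time derivative of $\psi\,e^{-i\int\bar\Phi\,dt}$ has $L^2$ norm at most $C\mathcal D^{1/2}$ on this disc. While $\int\mathcal D^{1/2}$ stays below a small constant, the zero of $\chi_0*\psi$ therefore remains nondegenerate and moves with speed at most $C\mathcal D^{1/2}$.

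Together the two bounds give $|b_i(t')-b_i(t)|\le C\Lambda\int_t^{t'}\mathcal D^{1/2}$. Across each non-calm interval we interpolate along a straight line, with speed proportional to $\mathcal D^{1/2}$. Then $b_i$ is absolutely continuous, and almost everywhere

$$|\dot b_i|\le C\mathcal D^{1/2}\ \ \text{(calm times)},\qquad|\dot b_i|\le C\Lambda\mathcal D^{1/2}\ \ \text{(all times)}. \tag{17}$$

*Step 2: cancellation of the logarithm.* Fix $i$ and a unit vector $e$, and write $b=b_i$, $\xi=\xi_e$, $\zeta=\zeta_e$. Let $\chi$ be a smooth radial cutoff, equal to $1$ on $B_1$ and supported in $B_2$. Put $\chi_\ell(y)=\chi(y/\ell)$, where $\ell=\delta r$ and $\delta<1/8$ is fixed. Also put $Z=\chi U/\int\chi|U|^2$. All these profiles are evaluated at $y=x-b(t)$. Define

$$A=\int\bar\xi\psi,\qquad B=\int\bar Z\psi,\qquad G=(B,A)-\alpha\int\chi_\ell\zeta\Phi .$$

Since $\|\chi_\ell\zeta\|\le C\Lambda^{1/2}$, we have $|G|\le C\Lambda=o(r)$.

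Now let $\bar\Phi$ be the mean of $\Phi$ on $B_1(b)$. The functional $(B,A)$ is invariant under constant phase rotations, so $\bar\Phi$ drops out of its derivative:

$$\frac d{dt}(B,A)=\Big(B,\int\bar\xi Y\Big)+\Big(\int\bar ZY,A\Big),\qquad Y=i(\Phi-\bar\Phi)\psi+w+\dot b\cdot\nabla\psi .$$

At calm times $\psi\to e^{i\vartheta}U$ locally. Hence $B\to e^{i\vartheta}$, and $A\to0$ because $\bar\xi U$ is odd.

The tails of the integrals are controlled by $\xi=O(|y|^{-3})$, by the uniform local bound on $\nabla\psi$ at calm times, and by

$$\int(1+|y|)^{-3}|\Phi-\bar\Phi|^2\le C\|\nabla\Phi\|^2 .$$

The last inequality follows from the Poincaré inequality on dyadic discs. We may thus replace $\psi$ by $e^{i\vartheta}U$ in $Y$, keeping the term $w$ as it is, with an error $o(\mathcal D^{1/2})$. Equations (6), (7) and (17) give

$$\frac d{dt}(B,A)=\gamma\,e\cdot\dot b+\int(e^{i\vartheta}\xi,w)-\sigma\int\nabla\zeta\cdot\nabla\Phi+o(\mathcal D^{1/2}). \tag{18}$$

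The equation for the conserved field gives

$$\alpha\frac d{dt}\int\chi_\ell\zeta\Phi=\int(i\chi_\ell\zeta\psi,w)-\sigma\int\nabla\zeta\cdot\nabla\Phi+o(\mathcal D^{1/2}). \tag{19}$$

Here we used $\nabla(\chi_\ell\zeta)\to\nabla\zeta$ in $L^2$. The term due to the motion of $b$ is at most $C|\dot b|\|\Phi\|$, which is $o(\mathcal D^{1/2})$ by Lemma 1.

The terms containing $\nabla\Phi$ cancel in the difference of (18) and (19). For the terms containing $w$, we have

$$\|\chi_\ell(\partial_e\psi+i\zeta\psi)-e^{i\vartheta}\xi\|\le C\delta+o(1).$$

On $B_\rho(b)$ this follows from Lemma 2(b). Outside it follows from Lemma 2(c), since $\zeta+q_i\partial_e\theta$ decays exponentially and the other vortices contribute $O(1/r)$ to $u_*$ on a disc of radius $2\delta r$. Consequently

$$\dot G=\gamma\,e\cdot\dot b+\int\chi_\ell(\partial_e\psi,w)+[O(\delta)+o(1)]\,\mathcal D^{1/2}.$$

By (4), the remaining integral equals $-\int e\cdot S\,\nabla\chi_\ell$. On the annulus $\ell<|y|<2\ell$ the field $u_*$ is bounded in $L^2$. Lemma 2(c) therefore allows us to replace $S$ there by $u_*\otimes u_*-\frac12|u_*|^2I$, at a cost $o(1/r)$.

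This tensor is divergence free away from the vortices, so its flux can be computed on a small circle about $b$. The flux is $2\pi q_i(v_1e_2-v_2e_1)$, where $v$ is the value at $b$ of the part of $u_*$ due to the other vortices. This equals $e\cdot\nabla_iW$. We conclude that at almost every calm time

$$\gamma\,e\cdot\dot b+e\cdot\nabla_iW=\dot G+o(1/r)+[O(\delta)+o(1)]\,\mathcal D^{1/2}. \tag{20}$$

*Step 3: integration in time.* At non-calm times we use (17), the bound $\|\nabla\psi\|+\|\Phi\|\le C\Lambda^{1/2}$, and $1/r\le R^{-\beta}<\mathcal D^{1/2}$. The exact expressions for the derivatives then bound $|\dot G|$, $|\dot b|$ and $|\nabla_iW|$ by $C\Lambda^2\mathcal D^{1/2}$. These times contribute at most

$$C\Lambda^2R^\beta\int\mathcal D\,dt\le C\Lambda^3R^\beta=o(r).$$

Every mutual distance changes by a bounded factor, so $W$ changes by $O(1)$. Lemma 2(d) and Eq. (2) then give $\int_{t_0}^t\mathcal D=O(1)$, and hence $\int_{t_0}^t\mathcal D^{1/2}=O(r)$. Integrating (20), and sending $\delta\to0$ after $R\to\infty$, proves (16).

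Finally, $|\nabla_iW|\le4\pi N/r$, so (16) bounds each displacement by $r/16+o(r)$. The restriction to $r/4$ is never reached, and Step 1 continues the vortices over the whole interval. $\square$

### E. Annihilation and proof of the theorem

*Initial stage.* There is a calm time $t_0\le T_\beta=o(R^2)$. By (A2), (12) and Lemma 2(e), there is a core within $o(R)$ of each point $Ra_i(0)$ at that time. By (A1) and (15), these are the only cores, and their degrees are $q_i$.

*Between collisions.* Suppose that at a calm time $t_0=(s_0+o(1))R^2$ there are $n$ unit vortices at $R(a_i(s_0)+o(1))$, and that $H\le(n+1)\pi\Lambda$. Let $s_1$ be the next collision time of (9).

Apply Lemma 3 finitely many times with $r$ proportional to $R$, restarting each time at a calm time. Gronwall's inequality gives $b_i(t)/R-a_i(t/R^2)\to0$, uniformly up to any fixed $s<s_1$. By Lemma 2(d) and neutrality, $H=n\pi\Lambda+O(1)$ at these calm times.

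*Approach to a collision.* Choose $s<s_1$ so that the colliding pair has a small separation $\epsilon$. By regularity, all other distances exceed a constant $c_1>0$ independent of $\epsilon$. Now apply Lemma 3 repeatedly, each time with $r$ equal to the current separation $|z|$ of the pair.

While the other distances exceed $c_1R/2$, the other vortices exert a force $O(1/R)$. Comparing (16) with the motion of an isolated pair, we find in a stage starting at $t_0$ that

$$|z(t)|^2=r^2-\frac{8\pi}\gamma(t-t_0)+[O(\epsilon)+o(1)]\,r^2 .$$

Thus $r$ shrinks by a fixed factor in each stage. A stage lasts at most $\theta_0r^2$ and moves each vortex by at most $r/4$. Summing the geometric series, we reach a calm time with $|z|<R^{\beta'}$ after a time $O(\epsilon^2R^2)$. No vortex has moved by more than $O(\epsilon R)$, so the other distances do remain above $c_1R/2$. Lemma 2(d) now gives

$$H\le\pi(n-2+2\beta')\Lambda+O(1). \tag{21}$$

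*Disappearance of the pair.* Choose $p\in(\beta,1)$ with $n-2+2\beta'<np$. Within a further time $T_p=o(R^2)$ there is a $p$-calm time, which is also calm. Since $H$ does not increase, (21) and Lemma 2(a) give $\sum q_k^2<n$ at that time. By parity, $\sum q_k^2\le n-2$.

Cones of radius $c_1R/8$ in (12) and Lemma 2(e) show that the other $n-2$ vortices are still present and have moved by $o(R)$. They are therefore the only cores, and Lemma 2(d) gives $H=(n-2)\pi\Lambda+O(1)$. Letting $\epsilon\to0$ slowly as $R\to\infty$, we recover the hypothesis made between collisions, now with $n-2$ vortices and $s_0=s_1$. Induction carries the argument through all collisions.

*Conclusion.* The convergence of the vorticity follows from Lemma 2(e) at calm times, and extends to all times by (12). The energy formula extends to all non-collision times because $H$ is monotone.

At calm times up to any fixed $s<s_*$, the field has cores of nonzero degree, and hence zeros. At some time $(s_*+o(1))R^2$ it has no cores. Lemmas 1 and 2(c) then give $H=o(1)$, and this persists.

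The source term in $\partial_t\psi-\nabla^2\psi=i\Phi\psi+h\psi$ is now bounded in $L^2+L^\infty$. After one unit of time, $\psi$ is therefore Hölder continuous in space, uniformly in $R$ and $t$. Together with $\int h^2=o(1)$, this forces $\sup h=o(1)$, so no zero appears again. $\blacksquare$

### F. Random initial positions

It remains to show that regular arrangements are typical. We adapt the phase-space argument used by Dürr and Pulvirenti for Euler vortices [18]. Draw $N/2$ vortices of each sign independently from the density

$$\mathcal G(a)=N^{-1}e^{-\pi|a|^2/N}.$$

After dilation by $R$, the central density of this cloud is $R^{-2}$ for every $N$.

**Proposition.** *The arrangement is almost surely regular, and*

$$\mathrm{Prob}\{\text{at least }k\text{ annihilations by time }s\}\le\frac{(\pi^2Ns/\gamma)^k}{k!}. \tag{22}$$

*Proof.* Let $P_n$ be the product measure $\prod_{i\le n}\mathcal G(a_i)\,da_i$. The flow (9) preserves volume because $W$ is harmonic, and it decreases $\sum|a_i|^2$ by (10). If we start from $P_n$, the distribution at time $s$ of the trajectories that have not yet met a singularity is therefore bounded by $P_n$.

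For $n\ge4$, let $d_2$ be the second smallest pair distance. The set $\{d_2<2\epsilon\}$ has measure $O(\epsilon^4)$, and the integral of the speed over it is $O(\epsilon^3)$. A trajectory passing from $d_2\ge2\epsilon$ to $d_2\le\epsilon$ travels a distance of order $\epsilon$ inside this set. Such a passage by time $s$ thus has probability $O(s\epsilon^2)$. Almost surely, $d_2$ stays bounded below up to the first singularity.

Only one pair can then collide, and the other velocities are bounded. The separation $z$ of this pair obeys $d|z|^2/ds=8\pi q_iq_l/\gamma+O(|z|)$, so its charges are opposite.

Let $I$ be an open time interval and $\mathcal O$ an open set of positions of the other $n-2$ vortices. Suppose a given opposite pair collides during $I$ with the others in $\mathcal O$. For small $\epsilon$, it then crosses the shell $\epsilon<|z|<2\epsilon$ under the same conditions, with radial speed $4\pi/(\gamma|z|)$ to leading order. The other vortices contribute $O(\epsilon)$ to the flux through this shell. By Fatou's lemma, the probability of the event is at most

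$$|I|\,\frac{8\pi^2}\gamma\Big(\int\mathcal G^2\Big)P_{n-2}(\mathcal O)=\frac{4\pi^2}{\gamma N}\,|I|\,P_{n-2}(\mathcal O).$$

The survivors therefore again have a distribution bounded by a multiple of the product measure, and the argument can be iterated. This proves regularity. There are at most $N^2/4$ opposite pairs at each step, and integration over the $k$ ordered collision times gives (22). $\square$

For $s\le\gamma/300$ and $k\ge N/4$, the bound (22) is at most $e^{-N/4}$. The theorem transfers this to the field equations. For every $N$, as $R\to\infty$, model E retains more than half of its vortex energy $N\pi\ln R$ at time $\gamma R^2/300\Gamma$ with probability at least $1-e^{-N/4}$. The constant in this time does not depend on $N$. A mobility growing as $\ln R$ would instead remove the vortices on the shorter time scale $R^2/\ln R$.

## IV. SUMMARY AND OUTLOOK

We have derived the motion of well-separated vortices from the nonlinear equations of the two-dimensional model E. The conserved field cancels the far-field dissipation responsible for the model A logarithm, leaving the finite friction (5). The sound emitted by annihilations does not affect the limiting motion. Almost every finite neutral arrangement of spacing $R$ orders at a time $(s_*+o(1))R^2/\Gamma$, with $s_*$ determined by the Coulomb gas (9).

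In particular, the logarithmically divergent mobility proposed in Ref. [5] does not occur in the zero-temperature continuum equations. The pair argument used there gives the diffusive law (11) in place of $(t\ln t)^{1/2}$. This suggests that the measured exponent $0.54$ is a finite-time effect, although we have not proved this.

Two questions remain open here. We take $R\to\infty$ at fixed $N$, and a growth law for the infinite-temperature quench of an infinite system would require the opposite order of limits. Our results also do not decide the conjecture $\lambda=2$ of Ref. [5] for the autocorrelation exponent. A further problem is the extension to model F, where the static coupling should produce a transverse force [7] and the maximum principle used here is no longer available.
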